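\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}

\title{Finite-Size Effects on Decoding Waves: LDPC Codes with Optimal Scaling on the Erasure Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Low-density parity-check codes approach the capacity of the binary erasure channel under belief propagation as the block length $n$ grows. No code can have a gap to capacity of smaller order than $n^{-1/2}$. For spatially coupled codes, which are decoded by a traveling wave, the order $n^{-1/3}$ has been predicted. We show that belief propagation attains the optimal order $n^{-1/2}$ with parity-check matrices whose rows and columns all have weight $O((\log n)^{2+\eta})$, for any $\eta>0$. We first design a continuum model with an exactly balanced wave, which passes through populations of geometrically growing and then shrinking size. We then describe the decoder by a Markov chain and compensate its fluctuations locally, at a total cost of $O(\sqrt n)$ checks. We also prove that the usual uniform chain has a gap of order at least $n^{-1/3}$, whatever its degrees and coupling width.
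\end{abstract}

\section{Introduction}

A code of length $n$ and rate $R$, used on the binary erasure channel with erasure probability $\eps$, has gap to capacity $1-\eps-R$. If the gap of a family of codes decays like $n^{-1/\mu}$ at fixed error probability, then $\mu$ is called its scaling exponent. The number of erasures fluctuates by order $\sqrt n$, so $\mu\ge2$. Random codes attain this value under optimal decoding \cite{PPV}. Low-density parity-check (LDPC) codes \cite{Gallager} are decoded by the much cheaper belief propagation (BP) algorithm, and it is natural to ask whether this has a price in block length:
\begin{quote}
Are there parity-check matrices, with all row and column weights polylogarithmic in $n$, on which BP succeeds at a gap of order $n^{-1/2}$?
\end{quote}
Weights of order $\log n$ are needed for such a gap \cite{Gallager,SU}.

For a fixed degree distribution the transition of BP has width $n^{-1/2}$, as studied by Amraoui, Montanari, Richardson and Urbanke \cite{AMRU} and by Dembo and Montanari \cite{DM}. It takes place at the BP threshold, however, and not at capacity. The capacity-achieving sequences of Luby, Mitzenmacher, Shokrollahi and Spielman \cite{LMSS} close this distance with column weights as large as the inverse gap. Luby's LT codes \cite{Luby}, which are defined by a generator matrix, reach the gap $O(n^{-1/2}\log^2n)$ with the same decoder. Their average degree is logarithmic, but they rely on nodes of degree close to $\sqrt n$. Polar codes with large kernels have exponents arbitrarily close to $2$ under a different decoder \cite{FHMV,GRY}.

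In \cite{KRU}, Kudekar, Richardson and Urbanke show that large degrees can be avoided by coupling regular codes along a chain. Decoding starts at the boundary and travels through the chain as a wave. The boundary costs rate, and the wave may be stopped by fluctuations, for which Olmos and Urbanke propose a scaling law in \cite{OU}. In \cite{MHU}, Mondelli, Hassani and Urbanke argue heuristically that the scaling exponent of these codes is $3$. Kasai \cite{Kasai} recently showed by density evolution that in multidimensional coupling a shortened fraction of order $1/V$ suffices, where $V$ is the number of positions. To our knowledge the question above has remained open, even with additional logarithmic factors in the gap.

Here we answer it affirmatively, without such factors. For error probability $p\in[1/n,1/4]$ we obtain the gap $O(\sqrt{\log(1/p)/n})$, which is optimal up to the constant, with weights $O((\log n)^{2+\eta})$ (Theorem \ref{thm:main}). We also prove the lower-bound half of the prediction in \cite{MHU} for the erasure channel (Theorem \ref{thm:chain}). Thus no choice of parameters in the usual chain comes close to our construction.

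Our focus on finite-size effects along a wave comes from the work of Lang and Stannat on neural fields \cite{LS}. They treat the finite size of the populations separately from the passage to a continuum. Their Markov chain jumps at rates given by the local imbalance of the mean-field equation, so that its noise is carried by the moving front, and they evaluate this noise along the deterministic wave. Our construction has a similar two-step structure. The continuum wave is chosen first and has no imbalance at all. The finite-size noise is then determined along it, and just enough imbalance is added at each position to dominate the noise there. No theorem of \cite{LS} is used.

Several other ingredients have precedents. The matching of degree distributions is due to \cite{LMSS}, and self-matched distributions appear in \cite{PS}. Keeping a square-root reserve of usable checks is the idea of the robust soliton distribution \cite{Luby}. Poisson models and independent lifetimes are used for peeling in \cite{DN,JL}. What is new is a self-matched curve with power laws at both ends. It permits the deletion of almost all edges at nodes of large degree.

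We introduce the ensembles in section \ref{sec:models} and the Markov chain in section \ref{sec:MC}. Its fluctuations are estimated in section \ref{sec:fluct}. Section \ref{sec:sparse} contains the passage to a sparse matrix and the two theorems. The lower bound for the uniform chain is proved in section \ref{sec:proof}.

\subsection*{Assumptions and Notation}

We fix $\eps\in(0,1)$ and $\beta\in(1,2]$, and set $\alpha=1-1/\beta$ and $\ell=\log n$. Positive constants $c,C$ depend only on $\eps$ and $\beta$, and $n$ is assumed large.

Columns of a parity-check matrix are called variables and rows are called checks. Each variable is erased independently with probability $\eps$, and $\cE$ is the erased set. On this channel BP is equivalent to \emph{peeling} \cite{LMSS}. Start from $S=\cE$. Call a check \emph{light} if exactly one of its edges leads to $S$. As long as there is a light check, use it to remove its neighbor from $S$. The set $\cE$ is \emph{peelable}, and BP succeeds, if this ends with $S=\emptyset$. The outcome does not depend on the order of the steps, and subsets of peelable sets are peelable.

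\section{Population Models for Erasure Decoding}
\label{sec:models}

\subsection{The Uniform Chain}
\label{sec:uniform}

We use the socket version \cite{KYMP} of the ensemble of \cite{KRU}. Its parameters are positive integers $l,r,L,w,M$ with $w\le L$, such that $r$ and $w$ divide $Ml$. Each position in $\mathbb Z$ carries $M$ variables of degree $l$ and $Ml/r$ checks of degree $r$. If $0\le j-i<w$, then $Ml/w$ edges join the variable position $i$ to the check position $j$. At each position and on each side, the edges are attached to the sockets of the nodes by an independent uniform bijection.

Only the set $V$ of variables at positions $1,\dots,L$ is kept, so $n=ML$. Write $\cN(S)$ for the set of checks adjacent to $S$. As in \cite{KRU}, the design rate is $R=1-E|\cN(V)|/n$.

Heuristically, a front extends over $N=wM$ variables. Creating it costs of order $N$ checks, and moving it through the noise costs a fraction $N^{-1/2}$ of all checks. The sum $N+nN^{-1/2}$ is at least of order $n^{2/3}$. We will avoid the first cost by letting the front start small, grow to size $n$, and shrink again, without wasting checks on the way.

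\subsection{A Balanced Wave}

Set $h(t)=t+t^{1/\beta}$, and define $\varphi,f:(0,\infty)\to(0,\infty)$ by
\[
h(t)\,h(\varphi(t))=1,\qquad f(t)=t\varphi(t).
\]

\begin{lemma}\label{lem:curve}
The function $\varphi$ is decreasing, $\varphi\circ\varphi=\mathrm{id}$, and for $t>0$ and $s\ge1$,
\begin{equation}\label{eq:power}
s^{-\beta}\varphi(t)\le\varphi(st)\le s^{-1/\beta}\varphi(t),\qquad f(t)\le\min(t,1/t)^\alpha .
\end{equation}
There is a measure $\nu$ on $(0,\infty)$ of finite mass $Z$ such that
\begin{equation}\label{eq:laplace}
\varphi(t)=\int ae^{-at}\,\nu(da),\qquad \nu((0,1/u])+\nu([u,\infty))\le Cu^{-\alpha}\quad(u\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The defining relation is symmetric and $h$ is increasing, so $\varphi$ is a decreasing involution. Since $th'(t)/h(t)\in[1/\beta,1]$, we have $-t\varphi'(t)/\varphi(t)\in[1/\beta,\beta]$. The relation also gives $\varphi(t)\le t^{-1/\beta}$ and $\varphi(t)\le t^{-\beta}$. This proves (\ref{eq:power}).

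Let $g(s)$ be the unique positive solution of $g=s^\alpha(1+g)^\alpha$. Then $h(g^{-1/\alpha})=g^{-1/\alpha}(1+g)=1/s$, and hence
\[
\varphi(t)=g(h(t))^{-1/\alpha}.
\]
The iterates $g_0=0$, $g_{k+1}(s)=s^\alpha(1+g_k(s))^\alpha$ increase to $g$. Because $2\alpha\le1$, each $g_k$ with $k\ge1$ extends analytically to $\mathbb C\setminus(-\infty,0]$ and maps the upper half-plane into itself.

We use three standard facts \cite[Chapters 3 and 6]{SSV}. A positive function on $(0,\infty)$ with such an extension is a Bernstein function. Bernstein functions are closed under pointwise limits and composition. A completely monotone function of a Bernstein function is completely monotone. Since $h$ is a Bernstein function, $\varphi$ is completely monotone.

As $\varphi(\infty)=0$, Bernstein's theorem gives the representation in (\ref{eq:laplace}), with $Z=\int_0^\infty\varphi<\infty$. The tail bounds follow from (\ref{eq:power}) and the identities $\int_u^\infty\varphi=\int e^{-au}\nu(da)$ and $\int_0^{1/u}\varphi=\int(1-e^{-a/u})\nu(da)$.
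\end{proof}

To see the purpose of $\varphi$, give the erased variables weights $a$ and the checks weights $b$, both with intensity $K\nu$, and join them with intensity $ab/K$. The two populations have the same size. In the mean-field limit a variable is unresolved with probability $e^{-a\theta}$, and a check can resolve a given neighbor with probability $e^{-bx}$. The equilibrium conditions are $x=\varphi(\theta)$ and $\theta=\varphi(x)$, so every $\theta$ is an equilibrium. In the coordinate $\log(1/a)$, the profile $e^{-a\theta}$ is a rigid monotone front located at $\log\theta$. The population at this front has size about $Kf(\theta)$, which decays geometrically in both directions.

\subsection{The Tapered Ensemble}
\label{sec:tapered}

Let $\lambda\in[1,2\ell]$ and
\[
K=\eps\big(n+4\sqrt{n\lambda}\big)/Z,\qquad J=\lceil(3/\alpha+2)\log_2n\rceil .
\]
For integers $|j|\le J$ set
\[
s_j=Kf(2^j),\qquad \lambda_j=\lambda+|j|,\qquad \sigma_j=\sqrt{s_j\lambda_j}+\lambda_j .
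\]
We will see that $\sigma_j$ is the size of the noise at scale $j$. By (\ref{eq:power}),
\begin{equation}\label{eq:sum}
\sum_{|j|\le J}\sigma_j\le C\sqrt{n\lambda}+C\ell^2\le C\sqrt{n\lambda}.
\end{equation}

Let $C_1$ and $C_2$ be large constants, to be fixed in Propositions \ref{prop:survive} and \ref{prop:prune}, and let $\Lambda=C_2\ell$. The ensemble is defined as follows.
\begin{enumerate}[(i)]
\item The $n$ variables have independent weights $a_v$ with law $\nu/Z$.
\item The weights $b_c$ of the checks form a Poisson process with intensity
\[
K\nu+C_1\sum_{|j|\le J}\sigma_j\delta_{2^{-j}} .
\]
We call the checks from the first summand \emph{main} and the others \emph{reserve} checks.
\item Given the weights, $v$ and $c$ are joined by a Poisson number of edges with mean $a_vb_c/K$, independently for all pairs. This defines a multigraph $G$.
\item The pair $(v,c)$ is \emph{admissible} if
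\begin{equation}\label{eq:adm}
\varphi(\Lambda/a_v)\le\Lambda/b_c,\qquad\text{equivalently}\qquad\varphi(\Lambda/b_c)\le\Lambda/a_v .
\end{equation}
We set $H_{cv}=1$ if the pair is admissible and adjacent in $G$, and $H_{cv}=0$ otherwise.
\end{enumerate}
The code is the kernel of $H$. If a check is placed at position $\log\varphi(1/b)$, then (\ref{eq:adm}) removes all edges that reach more than $C\log\log n$ ahead of their variable. In this sense $H$ is a spatially coupled code.

\section{A Markov Chain Model for the Decoder}
\label{sec:MC}

We first study peeling on $G$. Extend the variables, with their edges and erasures, to an infinite sequence. Let $\cE^*$ be the erased set among the first $n'$ of them, where $n'$ is an independent Poisson variable with mean $n+4\sqrt{n\lambda}$. The weights of $\cE^*$ form a Poisson process with intensity $K\nu$, and $\cE\subset\cE^*$ with probability at least $1-e^{-\lambda}$. We enumerate the checks independently of the edges and peel $\cE^*$, always using the first light check.

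Given the weights, introduce independent exponential times $T_v$ of rate $a_v$ for $v\in\cE^*$, and independent Poisson processes $P_c$ of rate $b_c$ on $(0,\infty)$. Set
\[
X_\theta=\frac1K\sum_{v\in\cE^*}a_v1_{\{T_v>\theta\}},\qquad D(x)=\#\big\{c:|P_c\cap(0,x]|=1\big\}.
\]
Consider the following \emph{pairing procedure}. At time $T_v$, pair $v$ with the first unpaired check that has exactly one point in $(0,X_{T_v-}]$. If there is no such check, the procedure fails.

\begin{proposition}\label{prop:MC}
Given the weights, the sequence of pairs has the same law as the sequence of pairs (variable, check) used by the decoder on $G$. Moreover, on an extension of the probability space there is a Poisson process $\Pi$ of intensity $K$ on $(0,\infty)^2$ with the following property. If the procedure fails at time $\theta$ and $x=X_{\theta-}$, then
\begin{equation}\label{eq:fail}
D(x)\le\Pi\big((0,\theta]\times(0,x]\big).
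\end{equation}
\end{proposition}

\begin{proof}
Describe the decoder by the current set $S$ and the number $d_c$ of edges from each check into $S$. Initially the $d_c$ are independent Poisson variables with means $b_cX_0$. By induction, given the states visited so far, the endpoints of the edges into $S$ are independent with probabilities $a_v/\sum_{u\in S}a_u$. So the state is a Markov chain. In one step, the first light check is used, a variable $v$ is drawn with these probabilities, and each other edge disappears independently with probability $a_v/\sum_{u\in S}a_u$.

In the pairing procedure let $S=\{v:T_v>\theta\}$. Let $d_c=|P_c\cap(0,X_\theta]|$ for unpaired checks and $d_c=0$ for paired ones. Given the past states, the points counted by the $d_c$ are independent and uniform on $(0,X_\theta]$. The next variable is drawn proportionally to its weight, and its removal multiplies $X$ by $1-a_v/\sum_{u\in S}a_u$. The two chains therefore have the same initial law and the same transitions.

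Let $\xi_v$ be the point in $(0,X_{T_v-}]$ of the check paired with $v$. From the time of failure on, take for $\xi_v$ a fresh uniform point of that interval. A check is selected on the basis of counts only, and it is never inspected again. Hence, given the weights and all $T_v$, the ratios $\xi_v/X_{T_v-}$ are independent and uniform on $(0,1]$.

The process $X$ jumps at rate $KX_{\theta-}$. The family $(T_v,\xi_v)$ can thus be generated from a Poisson process $\Pi$ of intensity $K$: whenever a point $(\theta,\xi)$ of $\Pi$ satisfies $\xi\le X_{\theta-}$, assign it to a remaining variable drawn proportionally to its weight. We may therefore assume that all $(T_v,\xi_v)$ are points of such a $\Pi$.

At a failure, every check counted by $D(x)$ has already been paired with some $v$, and this $v$ has $T_v<\theta$ and $\xi_v\le x$. This gives (\ref{eq:fail}).
\end{proof}

For fixed $x$ and $\theta$, the main checks contribute $Kx\varphi(x)$ to the mean of the left-hand side of (\ref{eq:fail}). The right-hand side has mean $Kx\theta$. The supply of light checks is thus governed by the imbalance $\varphi(x)-\theta$, which plays the role of the jump rate in \cite{LS}.

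\section{Fluctuations along the Wave}
\label{sec:fluct}

\subsection{Maximal Inequalities}

\begin{lemma}\label{lem:max}
Let $\tau>0$.
\begin{enumerate}[(i)]
\item Consider a Poisson process of intervals, of which on average at most $s$ meet a given interval $I$. Let $Y(x)$ be the number that contain $x$. With probability at least $1-4e^{-\tau}$,
\[
\sup_{x\in I}|Y(x)-EY(x)|\le8(\sqrt{s\tau}+\tau).
\]
\item For $t>0$, with probability at least $1-2e^{-\tau}$,
\[
\sup_{\theta\ge t}|X_\theta-\varphi(\theta)|\le14\Big(\sqrt{\frac{\tau\varphi(t)}{Kt}}+\frac{\tau}{Kt}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a centered process has independent increments, and its terminal value $W$ satisfies $\log Ee^{uW}\le su^2$ for $|u|\le1/2$. Doob's inequality with $|u|=\min(1/2,\sqrt{\tau/s})$ bounds the supremum of its modulus by $4(\sqrt{s\tau}+\tau)$, with probability at least $1-2e^{-\tau}$.

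For (i), discard the intervals that do not meet $I$. Then $Y(x)$ is the number of intervals that have started at $x$ minus the number that have ended. Both are Poisson counting processes with terminal mean at most $s$.

For (ii), the pairs $(a_v,T_v)$ form a Poisson process. So $Kt(X_\theta-\varphi(\theta))$ is centered and has independent increments as $\theta$ decreases from $\infty$ to $t$. For $|u|\le1/2$, the logarithmic moment generating function of its terminal value is
\[
K\int(e^{uat}-1-uat)e^{-at}\nu(da)\le\frac{u^2K}2\int(at)^2e^{-at/2}\nu(da)\le\frac2eu^2Kt\varphi(t/4).
\]
By (\ref{eq:power}) this is at most $12u^2Kf(t)$.
\end{proof}

\subsection{Survival of the Wave}

By (\ref{eq:laplace}), with probability $1-O(n^{-2})$ we have $|\cE^*|\le2n$ and
\begin{equation}\label{eq:range}
n^{-3/\alpha}\le a_v\le n^{3/\alpha}\qquad\text{for all }v\in\cE^*.
\end{equation}
In this case all positive values of $X$ lie in $[2^{-J},2^J]$.

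\begin{proposition}\label{prop:survive}
If $C_1$ is large enough, the pairing procedure fails with probability at most $Ce^{-\lambda}$.
\end{proposition}

\begin{proof}
Fix $|j|\le J$ and let $I=[2^j,2^{j+1}]$. Choose an absolute constant $A$ with $A/2>56(1+\sqrt A)$, and set
\[
\eta_j=\frac{A\sigma_j}{K2^j},\qquad q=K2^j\big(\varphi(2^j)+\eta_j\big)=s_j+A\sigma_j .
\]
Since $\lambda_j\le\sigma_j$,
\begin{equation}\label{eq:q}
\sqrt{q\lambda_j}+\lambda_j\le(1+\sqrt A)\sigma_j .
\end{equation}
We establish three estimates. Each holds for all $x\in I$ simultaneously, with probability at least $1-5e^{-\lambda_j}$.

\emph{The wave is not late.} Let $t=\varphi(2^{j+1})+\eta_j$. Then $\varphi(t)\le2^{j+1}$, and $Kt2^j\ge q/4$ by (\ref{eq:power}). Lemma \ref{lem:max}(ii) and (\ref{eq:q}) give
\[
\sup_{\theta\ge t}|X_\theta-\varphi(\theta)|\le56(1+\sqrt A)\,2^j\sigma_j/q .
\]
For $x\in I$, put $z=\eta_j/(\varphi(x)+\eta_j)\ge A\sigma_j/q$. Then (\ref{eq:power}) gives
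\[
\varphi\big(\varphi(x)+\eta_j\big)\le x(1-z)^{1/2}\le x-\tfrac A2\,2^j\sigma_j/q .
\]
Since $\varphi(x)+\eta_j\ge t$, we obtain $X_{\varphi(x)+\eta_j}<x$. As $X$ is nonincreasing,
\begin{equation}\label{eq:late}
X_{\theta-}=x\in I\quad\Longrightarrow\quad\theta\le\varphi(x)+\eta_j .
\end{equation}

\emph{The demand for checks.} Let $Y(x)=\Pi\big((0,\varphi(x)+\eta_j]\times(0,x]\big)$. Each point of $\Pi$ is counted for an interval of values of $x$, and on average at most $2q$ points are counted for some $x\in I$. Moreover, $EY(x)\le Kf(x)+2A\sigma_j$. By Lemma \ref{lem:max}(i) and (\ref{eq:q}),
\begin{equation}\label{eq:demand}
Y(x)\le Kf(x)+C_3\sigma_j
\end{equation}
with an absolute constant $C_3$.

\emph{The supply of checks.} A check is counted by $D(x)$ when $x$ lies between its first and second point. For the main checks these intervals form a Poisson process, and the mean count at $x$ is $K\int bxe^{-bx}\nu(db)=Kf(x)$.

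Write $y=b2^j$. The interval of a check of weight $b$ meets $I$ with probability $ye^{-y}+e^{-y}(1-e^{-y})\le2ye^{-y}$. So on average at most $2s_j$ of the intervals meet $I$. By Lemma \ref{lem:max}(i), the main checks contribute at least $Kf(x)-12\sigma_j$.

Now consider the reserve checks of weight $2^{-j}$ that have one point in $(0,2^j]$ and none in $(2^j,2^{j+1}]$. They are counted for every $x\in I$, and their number is Poisson with mean $C_1e^{-2}\sigma_j$. If $C_1\ge8e^2$, it exceeds half its mean with probability at least $1-e^{-\lambda_j}$. Hence
\begin{equation}\label{eq:supply}
D(x)\ge Kf(x)+(C_1e^{-2}/2-12)\sigma_j .
\end{equation}

Fix $C_1$ with $C_1e^{-2}/2>C_3+12$. Then (\ref{eq:late}), (\ref{eq:demand}) and (\ref{eq:supply}) exclude (\ref{eq:fail}) for $x\in I$. It remains to sum over $j$, using $\sum_je^{-\lambda_j}\le3e^{-\lambda}$, and to add the probability $O(n^{-2})$ that $X$ takes a positive value outside $[2^{-J},2^J]$.
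\end{proof}

\section{The Sparse Code}
\label{sec:sparse}

\subsection{Removal of Long Edges}

The graph $G$ has nodes of polynomial degree. A variable of large weight, however, is resolved long before most of its checks can become light. The edges to these checks are never used.

\begin{proposition}\label{prop:prune}
If $C_2$ is large enough, then with probability $1-O(n^{-2})$ all pairs formed by the procedure are admissible.
\end{proposition}

\begin{proof}
By union bounds and Lemma \ref{lem:max}(ii) with $\tau=3\ell$, the following statements hold together with (\ref{eq:range}), with probability $1-O(n^{-2})$:
\begin{enumerate}[(i)]
\item $T_v\le4\ell/a_v$ for every $v\in\cE^*$;
\item every $P_c$ has at least two points in $(0,4\ell/b_c]$;
\item $X_t\ge\varphi(t)/2-C\ell/(Kt)$ for all $t=2^i$ with $|i|\le J$.
\end{enumerate}
Let $v$ be paired with $c$ and set $x=X_{T_v-}$. Then $x\ge a_v/K$, and $x<4\ell/b_c$ by (ii). Let $\theta=4\ell/a_v$ and choose $t=2^i\in[\theta,2\theta)$. By (\ref{eq:range}) we have $|i|\le J$, and by (i) we have $X_t\le x$. Therefore
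\[
\varphi(4\ell/a_v)\le4\varphi(t)\le8X_t+Ca_v/K\le Cx\le C\ell/b_c .
\]
This implies (\ref{eq:adm}) once $C_2$ exceeds $4$ and the last constant.
\end{proof}

\begin{proposition}\label{prop:degree}
With probability $1-O(n^{-2})$, every row and column of $H$ has weight at most $C\ell^{1+\beta}$.
\end{proposition}

\begin{proof}
For a node of weight $a$ on either side, set $t=\varphi(\Lambda/a)/\Lambda$. By (\ref{eq:adm}), its admissible partners are the nodes of weight at most $1/t$. By (\ref{eq:power}) and (\ref{eq:laplace}),
\[
a\varphi(t)\le a\Lambda^\beta\varphi(\varphi(\Lambda/a))=\Lambda^{1+\beta},\qquad\int_{(0,1/t]}b\,\nu(db)\le e\varphi(t).
\]
Given its weight, a check thus has a binomial number of neighbors, with mean at most $\frac n{ZK}e\Lambda^{1+\beta}\le e\Lambda^{1+\beta}/\eps$.

Given its weight, a variable has a Poisson number of neighbors. The main checks contribute at most $e\Lambda^{1+\beta}$ to the mean. For the reserve checks we use $\sigma_j\le s_j+2\lambda_j$, and bound the probability of adjacency by $a2^{-j}/K$ in the first term and by $1$ in the second. Their contribution is at most
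\[
C_1\sum_{j:\,2^j\ge t}a\varphi(2^j)+2C_1\sum_{|j|\le J}\lambda_j\le Ca\varphi(t)+C\ell^2,
\]
since the first sum is geometric by (\ref{eq:power}). Chernoff's bound and a union bound complete the proof.
\end{proof}

\subsection{Optimal Scaling}

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$ and $\beta\in(1,2]$. There is a constant $C$ such that for all $n\ge C$ and $p\in[1/n,1/4]$ there is a binary parity-check matrix $H$ with $n$ columns and the following properties.
\begin{enumerate}[(i)]
\item $H$ has at most $\eps n+C\sqrt{n\log(1/p)}$ rows.
\item Every row and every column has weight at most $C(\log n)^{1+\beta}$.
\item BP on $H$ recovers all erased bits with probability at least $1-p$.
\end{enumerate}
For a suitable $\lambda$, a matrix drawn as in section \ref{sec:tapered} has these properties with probability at least $1/2$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:MC}, \ref{prop:survive} and \ref{prop:prune}, the following event has probability at least $1-C_4e^{-\lambda}$, with a constant $C_4\ge1$. We have $\cE\subset\cE^*$, and the decoder peels $\cE^*$ on $G$ using admissible pairs only.

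Each check used has a single edge of $G$ into the current set, and this edge survives the pruning. The same sequence of steps is therefore valid in the pruned graph. So $\cE^*$ is peelable there, and $\cE$ is peelable for $H$.

Take $\lambda=\log(4C_4/p)$, which lies in $[1,2\ell]$ for large $n$. By Markov's inequality, (iii) fails with probability at most $1/4$ over the choice of $H$. The number of rows is Poisson, with mean at most $\eps n+C\sqrt{n\lambda}$ by (\ref{eq:sum}). So (i) fails with probability at most $1/8$. Proposition \ref{prop:degree} gives (ii).
\end{proof}

\begin{remark}
A matrix of rank $m$ cannot correct more than $m$ erasures. The binomial tail then forces $m\ge\eps n+c\sqrt{n\log(1/p)}$ in the range of the theorem, so (i) is optimal up to the constant under any decoder.

Decoding takes $O(n(\log n)^{1+\beta})$ operations. So does encoding, after preprocessing. Indeed, some peelable set has at least $\eps n-\sqrt n$ elements. It puts $H$ into triangular form up to $g=O(\sqrt{n\log n})$ rows, and the encoder of \cite{RU} needs $O(g^2)$ operations beyond the sparse part.
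\end{remark}

\subsection{Comparison with the Uniform Chain}

\begin{theorem}\label{thm:chain}
For every $\eps\in(0,1)$ there are $c,n_0>0$ with the following property. Consider the ensemble of section \ref{sec:uniform}, with arbitrary parameters $l,r,L,w,M$ and $n\ge n_0$. If BP succeeds with probability at least $1/2$, averaged over the ensemble, then the design rate satisfies
\[
1-\eps-R\ge cn^{-1/3}.
\]
\end{theorem}

The proof occupies section \ref{sec:proof}. We do not prove a matching upper bound for the uniform chain. We also leave open whether the weights in Theorem \ref{thm:main} can be lowered to $O(\log n)$, and whether the theorem extends to other channels.

\section{Proof of Theorem \ref{thm:chain}}
\label{sec:proof}

Set $\gamma=1-\eps-R$ and $N=wM$. We divide the positions into consecutive \emph{blocks} of length $w$, so that a full block contains $N$ variables. For a set $S$ of variables define
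\[
\Phi(S)=|\cN(S)|-|S| .
\]
A peeling step removes one element from $S$ and at least one from $\cN(S)$. Hence \emph{$\Phi$ does not increase during peeling, and $\Phi\ge0$ on all subsets of a peelable set.} We will show that $\Phi(\cE)$ must pay for both costs described in section \ref{sec:uniform}.

\subsection{Reductions}

Constants $r_0,\gamma_0,N_0,n_0$ are chosen in this order, depending only on $\eps$. We may assume $\gamma\le\gamma_0\le(1-\eps)/2$. Counting edges gives $nl/r\le|\cN(V)|\le2nl/r$, and success requires $|\cE|\le|\cN(V)|$. Therefore
\begin{equation}\label{eq:ratio}
\eps/3\le l/r\le\eps+\gamma\le(1+\eps)/2 .
\end{equation}

The events that individual checks have no neighbor in $V$ are independent for different positions. At the same position they are negatively correlated, since edges are sampled without replacement. Thus $\operatorname{Var}|\cN(V)|\le E|\cN(V)|\le n$, and with probability at least $0.9$,
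\begin{equation}\label{eq:budget}
\Phi(\cE)\le|\cN(V)|-|\cE|\le\gamma n+C\sqrt n .
\end{equation}

\emph{We may assume $r\ge r_0$.} Given the graph, $|\cN(\cE)|$ has mean at most $(1-(1-\eps)^r)|\cN(V)|$. By the Efron--Stein inequality its variance is at most $nl^2$. If $r<r_0$, then with probability at least $0.9$,
\[
\Phi(\cE)\le\big(1-(1-\eps)^{r_0}\big)(\eps+\gamma_0)n-\eps n+O(\sqrt n).
\]
This is negative for small $\gamma_0$ and large $n$, contrary to the hypothesis.

\emph{We may assume $N\ge N_0$.} Any $k$ consecutive blocks are adjacent to at most $(k+1)Nl/r$ checks. By (\ref{eq:ratio}) this is less than $kN$ for some $k=k(\eps)$. If $N<N_0$, then with probability tending to $1$ as $n\to\infty$ some such stretch is erased entirely, and BP fails.

From now on $o(1)$ refers to $N\to\infty$, uniformly in the other parameters.

\subsection{Checks That Miss a Dense Set}

Let $S[j]$ be the number of elements of $S$ at positions $j-w+1,\dots,j$. Let $Q_b$ be the set of checks at the positions of blocks $b$ and $b+1$. It contains all neighbors of block $b$, has neighbors only in blocks $b-1,b,b+1$, and has at most $2N$ elements.

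\begin{lemma}\label{lem:miss}
Let $\zeta,\kappa>0$, and let $r$ be large in terms of $\zeta$ and $\kappa$. Fix $b$ and a family $\mathcal S$ of at most $e^{\kappa N}$ sets of variables, independently of the graph. With probability at least $1-e^{-\kappa N}$, the following holds for all $S\in\mathcal S$. Among the checks of $Q_b$ at positions $j$ with $S[j]\ge\zeta N$, fewer than $4\kappa N/(\zeta r)$ lie outside $\cN(S)$.
\end{lemma}

\begin{proof}
Fix $S$ and a set of $d=\lceil4\kappa N/(\zeta r)\rceil$ such checks, with $d_j$ of them at position $j$. Give each edge at variable position $i$ the value $1-S_i/M$, where $S_i$ counts the elements of $S$ at $i$. Condition on the bijections on the check side. The probability that no edge of the chosen checks is attached to $S$ is at most the product of the values of these edges.

At position $j$ these edges form a uniform sample of size $rd_j$, without replacement, from edges of average value $1-S[j]/N$. By Maclaurin's inequality, the expected product is at most
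\[
\prod_j(1-S[j]/N)^{rd_j}\le e^{-\zeta rd}.
\]
For large $r$ there are at most $(2eN/d)^d\le(e\zeta r/2\kappa)^d\le e^{\zeta rd/2}$ choices of the checks. The union bound gives $e^{\kappa N-\zeta rd/2}\le e^{-\kappa N}$.
\end{proof}

Until the last subsection we consider chains of at most $3N$ blocks. For each $b$, apply the lemma to all subsets of blocks $b-1,b,b+1$, with $\kappa=3$ and $\zeta=\eps/60$. With $\rho=720/(\eps r)$, we find that the following event has probability $1-o(1)$.
\begin{quote}
$\cG$: for all $S$ and $b$, at most $\rho N$ checks of $Q_b$ at positions with $S[j]\ge\eps N/60$ lie outside $\cN(S)$.
\end{quote}
We take $r_0$ so large that $\rho\le\eps/100$.

Call an erased set \emph{regular} if the number of its elements in any $w$ consecutive positions of the chain differs from $\eps N$ by at most $\eps(1-\eps)N/100$. By Hoeffding's inequality, $\cE$ is regular with probability $1-o(1)$.

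\subsection{The Cost of Creating a Front}

\begin{lemma}\label{lem:front}
If $\cG$ holds and $\cE$ is regular and peelable, then $\Phi(\cE)\ge\eps N/10$.
\end{lemma}

\begin{proof}
Let $k=\lceil\eps N/30\rceil$. Let $S$ be the last state of the decoder in which some block $b$ contains at least $k$ elements. Then the part $S'$ of $S$ in block $b$ has exactly $k$ elements, and no block has more. Let $S''$ be the part of $S$ outside blocks $b-1,b,b+1$. The sets $\cN(S')$ and $\cN(S'')$ are disjoint and $\Phi(S'')\ge0$. Therefore
\[
\Phi(\cE)\ge\Phi(S)\ge|\cN(S')|-3k .
\]
If $i$ is a median position of $S'$, then $S'[j]\ge k/2$ for $i\le j<i+w$. By $\cG$ and (\ref{eq:ratio}), $|\cN(S')|\ge(\eps/3-\rho)N$, and the claim follows.
\end{proof}

\subsection{The Cost of Moving a Front}

Adding $c\sqrt N$ erasures to a block hardly changes the law of $\cE$. We show that the decoder can absorb them only if it would otherwise have wasted a comparable number of checks near that block.

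\begin{lemma}\label{lem:move}
Suppose the chain consists of $2B+1$ full blocks, with $4\le B\le N$, and $\cE$ is peelable with probability at least $1/2$. Then
\[
P\big(\Phi(\cE)\ge c_1B\sqrt N\big)\ge1/80
\]
for a constant $c_1=c_1(\eps)\in(0,1)$.
\end{lemma}

\begin{proof}
Number the blocks from $-B$ to $B$ and let $N_1=\lceil0.7\eps N\rceil$. Call $S$ \emph{$k$-dense} if it has at least $N_1$ elements in every block $|b|\le k$. Define
\[
\Psi_k(\cE)=\min\{\Phi(S):S\subset\cE,\ S\text{ is $k$-dense}\}.
\]
If $\cE$ is regular and peelable, then $0\le\Psi_1(\cE)\le\dots\le\Psi_B(\cE)\le\Phi(\cE)$.

\emph{Filling a block.} Assume $\cG$. Let $\cE$ be regular, let $S\subset\cE$ be $k$-dense, and let $|b|<k$. At all positions of $Q_b$ we have
\[
S[j]\ge(0.99-2\cdot0.31)\eps N\ge\eps N/3 .
\]
So adding the missing erased variables of block $b$ to $S$ adds at most $\rho N$ checks to $\cN(S)$. In particular,
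\begin{equation}\label{eq:fill}
\text{a minimizer for $\Psi_k$ misses at most $\rho N$ erased variables of each block $|b|<k$.}
\end{equation}

Next, condition on $\cE$. For each $b$, consider the sets obtained from the erased variables of blocks $b-1,b,b+1$ by deleting at most $\rho N$ from each block. Let $\kappa=\eps(1-\eps)/2500$. If $r_0$ is large, then $\rho$ is so small that there are at most $e^{\kappa N}$ such sets. Apply Lemma \ref{lem:miss} to them with $\zeta=\eps/3$. Let $\mathcal A$ be the event that its conclusion holds for all $b$, that $\cG$ holds, and that $\cE$ is regular. Then $P(\mathcal A)=1-o(1)$.

\emph{The perturbation.} Fix $1\le k\le B-2$ and let $m=\lfloor c_2\sqrt N\rfloor$. In each of the blocks $k$ and $-k$, choose $m$ non-erased variables uniformly at random, or all of them if there are fewer. Let $U$ be the chosen set and $\cE'=\cE\cup U$. Given their numbers of elements in each block, both $\cE$ and $\cE'$ are uniform. The binomial law is unimodal with maximal mass $O(N^{-1/2})$. So for small $c_2=c_2(\eps)$ the laws of $\cE$ and $\cE'$ are within $1/10$ in total variation. Hence the event $\mathcal A'$ that $\cG$ holds and $\cE'$ is regular and peelable satisfies
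\[
P(\mathcal A')\ge2/5-o(1).
\]

\emph{Adding $U$.} On $\mathcal A$, choose a minimizer $S$ for $\Psi_{k+2}(\cE)$ without reference to $U$. Let $W$ be the number of edges from $U$ to checks outside $\cN(S)$. Testing with $S\cup U$ gives
\begin{equation}\label{eq:add}
\Psi_{k+2}(\cE')\le\Psi_{k+2}(\cE)-2m+W .
\end{equation}
By (\ref{eq:fill}) and the definition of $\mathcal A$, each of $Q_k$ and $Q_{-k}$ contains fewer than $12\kappa N/(\eps r)$ checks outside $\cN(S)$. These have at most $12\kappa N/\eps$ edges. Each element of $U$ is uniform among at least $0.99(1-\eps)N$ variables. By the choice of $\kappa$, it follows that $E(W1_{\mathcal A})\le m/100$.

\emph{Removing $U$.} On $\mathcal A'$, take a minimizer for $\Psi_{k+2}(\cE')$. By (\ref{eq:fill}) it has more than $N_1+m$ elements in each block $|b|\le k$. Peel it until, for the first time, one such block $b$ has exactly $N_1+m$ elements, and call the result $S'$. All these choices are made as functions of the graph and $\cE'$ alone. We have $\Phi(S')\le\Psi_{k+2}(\cE')$, and $S'\setminus U$ is a $k$-dense subset of $\cE$.

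If $|b|<k$, fill block $b$. This lowers $\Phi$ by at least $0.99\eps N-N_1-m-\rho N\ge2m$. Then delete $U$, which raises $\Phi$ by at most $2m$. In this case set $W'=0$. If $|b|=k$, delete $U$ from $S'$ and set $W'=|S'\cap U|$. In both cases,
\begin{equation}\label{eq:remove}
\Psi_k(\cE)\le\Psi_{k+2}(\cE')+W' .
\end{equation}
Given the graph and $\cE'$, the two parts of $U$ are uniform $m$-element subsets of $\cE'$ in their blocks. On $\mathcal A'$ the conditional mean of $W'$ is therefore at most
\[
m+m\,\frac{N_1+m}{0.99\eps N}\le\frac74m .
\]

\emph{Summation.} Let $\Delta_k=\min\{\Psi_{k+2}(\cE)-\Psi_k(\cE),2m\}$ if $\cE$ is regular and peelable, and $\Delta_k=0$ otherwise. On $\mathcal A\cap\mathcal A'$ the set $\cE$ is regular and peelable, so (\ref{eq:add}) and (\ref{eq:remove}) give $\Delta_k\ge2m-W-W'$. Since $\Delta_k\ge0$ and $0\le W'\le2m$,
\[
E\Delta_k\ge\frac m4P(\mathcal A')-2mP(\mathcal A^c)-\frac m{100}\ge\frac m{20}.
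\]
There are at least $B/4$ odd values $k\le B-2$. The average of the corresponding $\Delta_k$ lies in $[0,2m]$ and has mean at least $m/20$. It therefore exceeds $m/40$ with probability at least $1/80$. On this event $\cE$ is regular and peelable, and telescoping gives $\Phi(\cE)\ge\sum_{k\text{ odd}}\Delta_k\ge mB/160$.
\end{proof}

\subsection{Combination of the Two Costs}

Let $B=\lceil4\sqrt N/c_1\rceil$, which is at most $N$ when $N_0$ is large.

Suppose first that $L<(2B+1)w$. Then $n\le CN^{3/2}$. The conclusion of Lemma \ref{lem:front} and the bound (\ref{eq:budget}) hold together with positive probability. Hence
\[
\gamma n+C\sqrt n\ge\eps N/10\ge cn^{2/3},
\]
which proves the theorem in this case.

Suppose now that $L\ge(2B+1)w$, so that $n\ge N^{3/2}$. The first $2B+1$ blocks form a chain of the same kind. Its erased set $\cE_0$ is peelable with probability at least $1/2$. By Chebyshev's inequality, with probability at least $1-1/160$,
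\[
\Phi(\cE_0)\le(2B+2)N\,l/r-(2B+1)N\eps+C\sqrt{BN}.
\]
Together with Lemma \ref{lem:move} this yields
\[
(2B+1)N(l/r-\eps)\ge c_1B\sqrt N-N-C\sqrt{BN}\ge\tfrac12c_1B\sqrt N .
\]
By (\ref{eq:ratio}) we conclude that $\gamma\ge l/r-\eps\ge cN^{-1/2}\ge cn^{-1/3}$. \qed

\end{document}
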